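# Maximum-norm stability, maximal regularity and $H^\infty$-calculus for the finite element Stokes operator on Lipschitz polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the no-slip Stokes operator, discretized by standard mixed finite elements on a Lipschitz polygon or polyhedron, convex or not. We prove a maximum-norm resolvent estimate that is uniform in the mesh size and has no logarithmic factor. We also prove uniform maximal regularity and a uniformly bounded $H^\infty$-calculus in $L^q$ for $3/2-\varepsilon<q<\infty$, and for all $1<q<\infty$ on convex domains. The proof also covers the continuous Stokes operator on every bounded Lipschitz domain in two or three dimensions. In three dimensions, the last two properties were previously known on such domains only for $3/2-\varepsilon<q<3+\varepsilon$.

## 1. Introduction

### 1.1 Previous results

For the heat equation, maximum-norm analyticity and maximal regularity of the finite element semigroup are known on arbitrary polygons and polyhedra (Li [20]). Those proofs use Gaussian bounds, which the Stokes system does not have. To my knowledge, the best results for Stokes are the following.

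*Finite elements.* Kemmochi [17, 18] proved the $L^q$ resolvent estimate, maximal regularity and $L^q$-stability of the discrete Leray projection for $|1/q-1/2|<1/d$. For $d=3$ this means $6/5<q<6$. The domain is smooth and convex, and the discrete pressures are continuous. On polygons and polyhedra the available theory has $q=2$; see [3]. The $L^\infty$ resolvent estimate, an ingredient of the programme of Behringer, Leykekhman and Vexler [2] for pointwise error estimates, was open even on smooth domains.

*The continuous operator.* On bounded Lipschitz domains, maximal regularity and the $H^\infty$-calculus are known for $|1/q-1/2|<1/(2d)+\varepsilon$. This is due to Kunstmann and Weis [19], building on Shen [24], and to Gabel and Tolksdorf [9] for $d=2$. Recently Geng and Shen [13] ($d=2$) and Shen [25] ($d=3$) extended the resolvent estimate up to $q=\infty$. Liang [21] proved maximal regularity for all $1<q<\infty$ on $C^1$ domains.

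### 1.2 Setting

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded connected Lipschitz domain, scaled to have diameter $1$. Functions are complex valued, and we use the same symbols for scalar and vector function spaces.

**The case $h>0$.** Here $\Omega$ is a polygon or polyhedron with a conforming, shape-regular, quasi-uniform simplicial mesh of size $h$. Let $S_h$ be the space of continuous piecewise linear functions. The velocity space $V_h\subset H^1_0(\Omega)^d$ and the pressure space $Q_h\subset L^2(\Omega)$ consist of piecewise polynomials of bounded degree. Let $\omega_T$ be the union of the elements within distance $Ch$ of an element $T$. We assume:

**(A1)** $(S_h\cap H_0^1)^d\subset V_h$, and there is a linear projection $\Pi_h$ of $H^1_0$ onto $V_h$ with
$$(\pi,\operatorname{div}(v-\Pi_hv))=0\quad(\pi\in Q_h),\qquad h^{-1}\|v-\Pi_hv\|_{L^2(T)}+\|\nabla\Pi_hv\|_{L^2(T)}\le C\|\nabla v\|_{L^2(\omega_T)}.$$

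**(A2)** $S_h\subset Q_h$, and there is a linear projection $J_h$ of $L^2$ onto $Q_h$ with $\|J_h\pi\|_{L^2(T)}\le C\|\pi\|_{L^2(\omega_T)}$.

These are no-slip versions of the finite element assumptions in [16]. They hold for the MINI and conforming Crouzeix–Raviart elements, and for Taylor–Hood elements under the conditions of [14].

**The case $h=0$.** Here $\Omega$ is any domain as above. We put $V_0=H_0^1$, $Q_0=L^2$, $S_0=H^1$ and $\Pi_0=J_0=I$.

In both cases set
$$Z_h=\{v\in V_h:(\pi,\operatorname{div}v)=0\ \forall\pi\in Q_h\},\qquad Y_h=\{f\in L^2:(f,\nabla\chi)=0\ \forall\chi\in S_h\}.$$
Then $Y_0=L^2_\sigma$, and $Y_h$ contains both $Z_h$ and $L^2_\sigma$. Let $P_h$ be the orthogonal projection onto the $L^2$-closure of $Z_h$. Thus $P=P_0$ is the Leray projection and $P_h$ is its discrete version. The Stokes operator $A_h$ is the self-adjoint operator in the range of $P_h$ associated with the form $(\nabla u,\nabla v)$ on $Z_h$.

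Let $q_\Omega$ be the supremum of those $q$ for which $P$ is bounded on $L^q$. Then $q_\Omega>3$ if $d=3$ and $q_\Omega>4$ if $d=2$. Moreover $q_\Omega=\infty$ if $\Omega$ is convex or $C^1$ (see [8, 9, 12]). The admissible data are
$$Y_h^q=L^2\cap L^q\quad(q_\Omega'<q<q_\Omega),\qquad Y_h^q=Y_h\cap L^q\quad(q_\Omega\le q\le\infty).$$
In particular, solenoidal and discretely solenoidal fields are admissible for every $q$. Fix $\theta\in(0,\pi)$ and put
$$\Sigma_\theta=\{\lambda\ne0:|\arg\lambda|<\theta\},\qquad \mathcal R(\lambda)=\lambda(\lambda+A_h)^{-1}P_h .$$

### 1.3 Results

**Theorem 1.** *Let $q_\Omega'<q\le\infty$. The following hold with constants independent of $h\ge0$.*

**(a)** *For $f\in Y_h^q$, $\lambda\in\Sigma_\theta$ and $t>0$,*
$$\|\mathcal R(\lambda)f\|_q+\|P_hf\|_q+\|e^{-tA_h}P_hf\|_q+t\|A_he^{-tA_h}P_hf\|_q\le C\|f\|_q .$$

**(b)** *Let $q<\infty$ and $1<r<\infty$. If $u'+A_hu=P_hf$, $u(0)=0$ and $f\in L^r(0,\infty;Y_h^q)$, then*
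$$\|u'\|_{L^r(0,\infty;L^q)}+\|A_hu\|_{L^r(0,\infty;L^q)}\le C\|f\|_{L^r(0,\infty;L^q)} .$$

**(c)** *Let $q<\infty$. For $f\in Y_h^q$ and bounded holomorphic $\varphi$ on $\Sigma_\theta$,*
$$\|\varphi(A_h)P_hf\|_q\le C\|\varphi\|_\infty\|f\|_q.$$

For $h>0$ the theorem is new for every $q\neq2$. For $h=0$, part (a) is the theorem of [13, 25], while (b) and (c) are new on Lipschitz domains outside the range of [9, 19]. In the class of Lipschitz domains the range is sharp: the resolvent estimate can fail for $q<3/2$ if $d=3$, and for $q<4/3$ if $d=2$ [25]. We do not treat the $L^q$ bounds for velocity and pressure gradients that [17] obtains on smooth domains.

Theorem 1 rests on one pointwise bound. Let
$$\delta(x)=\operatorname{dist}(x,\partial\Omega),\qquad b_r=\frac r{r+\delta},\qquad \langle z\rangle_r=1+\frac{|z|}r.$$
With the exponent $\gamma=\gamma(\Omega)\in(0,1/8]$ from (R1) below, define
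$$K_r(x,y)=r^{-d}\langle x-y\rangle_r^{-d-3/2}+r^{-d}\big(b_r(x)b_r(y)\big)^{1+\gamma}\langle x-y\rangle_r^{-d+1-\gamma}.$$
We also write $K_r$ for the integral operator on $\Omega$ with this kernel.

**Theorem 2.** *Let $\lambda\in\Sigma_\theta$ and $\ell=\max\{h,\min\{|\lambda|^{-1/2},1\}\}$. If $f=f_0+\nabla\phi$ with $f_0\in Y_h$ and $\phi\in H^1$, then*
$$|\mathcal R(\lambda)f|^2\le C\,K_\ell\big(|f_0|^2+|\nabla\phi|^2\big)\quad\text{a.e. in }\Omega .$$
*For $h>0$ the same holds for all complex $\lambda$ with $|\lambda|\ge Nh^{-2}$. The constants $C$ and $N$ are independent of $h$, $\lambda$ and $f$.*

As an application, time-dependent error estimates reduce to stationary ones, such as those of [2].

**Corollary 3.** *Let $h>0$. Suppose $u\in H^1(0,t_*;L^2)\cap L^2(0,t_*;Z_0)$ and $p\in L^2(0,t_*;L^2)$ solve $\partial_tu-\Delta u+\nabla p=f\in L^2(0,t_*;L^2)$. Let $u_h'+A_hu_h=P_hf$ and $u_h(0)=P_hu(0)$. Define the Stokes projection $u_h^S(t)\in Z_h$ by*
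$$(\nabla u_h^S,\nabla v)=(\nabla u,\nabla v)-(p,\operatorname{div}v)\qquad(v\in Z_h).$$
*Then, for $1<r<\infty$ and $q_\Omega'<q<\infty$,*
$$\|u-u_h\|_{L^r(L^q)}\le C\|u-u_h^S\|_{L^r(L^q)},\qquad \|u-u_h\|_{L^\infty(L^\infty)}\le C\log(2+1/h)\,\|u-u_h^S\|_{L^\infty(L^\infty)},$$
*with $C$ independent of $h$ and $t_*$.*

### 1.4 Method

The starting point is the discrete Leray projection argument of Kaltenbach and Wichmann [16]. A discretely solenoidal field is almost orthogonal to a regular gradient $\nabla\psi$, because one may subtract from $\psi$ a piecewise linear pressure. They use this for slip conditions, where the gradient part of the Helmholtz decomposition is an admissible velocity.

With no-slip conditions it is not admissible. We therefore cut it off in a boundary layer of width $\ell$, which leaves a gain $\ell^s$ for every $s<1/2$. We apply this to a localized Neumann potential, whose De Giorgi–Nash decay is just enough to sum the far field. The result is that the pressure is a small perturbation on scales much larger than $\ell$.

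Absorbing the pressure on a large multiple of the parabolic scale is an idea of Abe, Giga and Hieber [1], also used in [13, 25].

## 2. Tools

Write
$$\Omega(x,r)=\Omega\cap B(x,r),\qquad \|g\|_{x,r}=\|g\|_{L^2(\Omega(x,r))},\qquad [g]_{x,r}=r^{-d/2}\|g\|_{x,r}.$$
Centres lie in $\Omega$ and radii are positive. Constants in $\lesssim$ and $\simeq$ do not depend on $h$, $\lambda$, points, radii or the functions involved. A *cutoff for $B(x,r)$* is a function $\eta\in C_c^\infty(B(x,2r))$ with $0\le\eta\le1$, $\eta=1$ on $B(x,r)$ and $|\nabla^k\eta|\lesssim r^{-k}$.

Let $I_h$ be a Scott–Zhang projection onto $S_h$ built from element averages. It has the usual local stability and approximation properties in Lebesgue and Sobolev norms. Put $I_0=I$. When $h=0$, all terms below containing $I-\Pi_h$, $I-J_h$ or $I-I_h$ vanish.

### 2.1 Known results

**(G)** There is $\kappa\ge1$ such that, for all $x$ and $r$, some domain $U(x,r)$ satisfies $\Omega(x,r)\subset U(x,r)\subset\Omega(x,\kappa r)$ and has two properties. Poincaré's inequality holds on $U$ with constant $Cr$. Every $a\in L^2(U)$ of mean zero equals $\operatorname{div}v$ for some $v\in H_0^1(U)$ with $r^{-1}\|v\|_2+\|\nabla v\|_2\lesssim\|a\|_2$. One takes a ball, a Lipschitz graph cylinder or $\Omega$ itself; see [10, §III.3].

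Also $|\Omega(x,r)|\simeq r^d$ for $r\lesssim1$, and $|\Omega(x,r)\cap\{\delta<t\}|\lesssim tr^{d-1}$.

**(R1)** (De Giorgi–Nash, after flattening and even reflection.) There is $\gamma\in(0,1/8]$ with the following property. Let $w\in H^1(\Omega)$ satisfy $(\nabla w,\nabla\zeta)=0$ for all $\zeta\in H^1(\Omega)$ supported in $B(x,\rho)$. Then $[\nabla w]_{x,r}\lesssim(\rho/r)^{1-2\gamma}[\nabla w]_{x,\rho}$ for $r\le\rho\lesssim1$. Since $|\nabla w|^2$ is subharmonic in $B(x,\min\{\delta(x),\rho\})$, this improves to
$$[\nabla w]_{x,r}\lesssim\Big(1+\frac{\rho}{r+\delta(x)}\Big)^{1-2\gamma}[\nabla w]_{x,\rho}.\tag{2.1}$$
**From now on $s=\frac12-\gamma$.**

**(R2)** As $0<s<1/2$, we have $H^s(\Omega)=[L^2,H_0^1]_s$ and $\|\delta^{-s}\xi\|_2\lesssim\|\xi\|_{H^s}$. Extension by zero is bounded on $H^{\pm s}$, and $\nabla:H^{1-s}\to H^{-s}$ is bounded [15, §1.4]. The projection $P$ is bounded on $H^s$ [8, 22].

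**(R3)** ([5, 23].) There are $q_0\in(d,4]$ and $\sigma\in(0,1/2)$ such that the solution $(z,\pi)\in Z_0\times L^2$ of $-\Delta z+\nabla\pi=a\in L^2$, $\int\pi=0$, satisfies
$$\|\nabla z\|_{q_0'}+\|\pi\|_{q_0'}\lesssim\|a\|_{W^{-1,q_0'}},\qquad \|z\|_{H^{1+\sigma}}+\|\pi\|_{H^\sigma}\lesssim\|a\|_{H^{\sigma-1}} .$$

**(R4)** ([6, 11].) There is a linear operator $\mathcal G$ with $\nabla\mathcal G\nabla\psi=\nabla\psi$ that is bounded $L^q\to W^{1,q}$ for $1<q<\infty$ and $H^t\to H^{1+t}$ for $|t|<1/2$. It is the negative adjoint of Bogovskiĭ's operator. We use it only for Theorem 1(c).

### 2.2 The kernel

The kernel $K_r$ is symmetric, and $K_r(x,y)\simeq K_{r'}(x',y')$ whenever $|x-x'|+|y-y'|\lesssim r\simeq r'$. Also $[g]^2_{x,Cr}\lesssim K_r(|g|^2)(x)$.

**Lemma 4.** *For $0<r\le1$ we have $K_r1\lesssim1$ and*
$$\int_\Omega K_r(x,z)K_r(z,y)\,dz\lesssim K_r(x,y).$$
*The operator $w\mapsto\sup_{0<r\le1}K_r|w|$ is bounded on $L^t(\Omega)$ for $1<t<\infty$.*

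*Proof.* Call the two summands $K_r^0$ and $K_r^1$, and put $k_r(x,y)=r^{-d}\langle x-y\rangle_r^{-d+1-\gamma}$. Let $0\le\varepsilon<1$. The last bound in (G) and the layer-cake formula give
$$\int_{\Omega(x,\rho)}b_r^{1+\gamma}\delta^{-\varepsilon}\lesssim\rho^{d-1}r^{1-\varepsilon}.$$
Summing over $\rho=2^jr$ yields
$$K_r^1(\delta^{-\varepsilon})\lesssim r^{-\varepsilon}b_r^{1+\gamma}.\tag{2.2}$$
In particular $K_r1\lesssim1$. Since $b_r(z)\le b_r(x)\langle x-z\rangle_r$ and $1+\gamma<3/2$, we have $K^0_r(b_r^{1+\gamma})\lesssim b_r^{1+\gamma}$. Together with (2.2) and $b_r\le 1$, this gives $K_r(b_r^{1+\gamma})\lesssim b_r^{1+\gamma}$.

For the composition bound it suffices, by symmetry, to integrate over $|z-y|\ge|x-y|/2$. There
$$K_r(z,y)\lesssim K_r^0(x,y)+b_r(z)^{1+\gamma}b_r(y)^{1+\gamma}k_r(x,y),$$
and the two bounds just proved give the claim.

Finally, $\sup_rK_r^0|w|$ is dominated by the Hardy–Littlewood maximal function, and $\sup_rK_r^1\lesssim\sum_{k\ge0}K^1_{2^{-k}}$. By (2.2), for $0<\varepsilon<1$,
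$$\sum_kK^1_{2^{-k}}(\delta^{-\varepsilon})\lesssim\sum_k2^{k\varepsilon}(1+2^k\delta)^{-1}\lesssim\delta^{-\varepsilon}.$$
Schur's test, with $\varepsilon=1/t$ and $\varepsilon=1/t'$, finishes the proof. ∎

For $0<\ell\le1$, write $F\prec_\ell G$ if $\|F\|_{y,\ell}\lesssim\|G\|_{y,C\ell}$ for all $y$. Call a weight $\varpi>0$ *$\ell$-moderate* if $\varpi(y)\simeq\varpi(y')$ for $|y-y'|\lesssim\ell$. Integration in $y$ shows that, for such weights,
$$F\prec_\ell G\quad\Longrightarrow\quad\int_\Omega |F|^2\varpi\lesssim\int_\Omega |G|^2\varpi .\tag{2.3}$$
The weights $K_R(x,\cdot)^{\pm1}$ are $\ell$-moderate, uniformly in $x$ and $R\ge\ell$.

## 3. Local estimates for the stationary problem

In Sections 3 and 4, $u\in Z_h$, $p\in Q_h$ and $g\in L^2$ satisfy
$$(\nabla u,\nabla v)-(p,\operatorname{div}v)=(g,v)\qquad(v\in V_h).$$
Such a $p$ exists whenever $A_hu=P_hg$. By (A1), for every constant $c'$,
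$$(p-c',\operatorname{div}v)=(\nabla u,\nabla\Pi_hv)-(g,\Pi_hv)\qquad(v\in H_0^1).\tag{3.1}$$
Choose $v$ by (G) with $\operatorname{div}v=p-c'$ on $U(x,r)$, where $c'$ is the mean of $p$ there. This gives
$$\inf_{c'}\|p-c'\|_{x,r}\lesssim\|\nabla u\|_{x,Cr}+r\|g\|_{x,Cr}\qquad(r\ge h).\tag{3.2}$$

We need two commutator estimates, obtained as in Bertoluzza [4]. Let $\eta$ be a cutoff for $B(x,r)$, $r\ge h$, and let $\eta_T$ be one of its values on $T$. Let $v\in H_0^1$, and let $c$ be a constant vector, with $c=0$ unless $B(x,2r)\subset\Omega$. Put $e=(I-\Pi_h)(\eta(v-c))$. Applying (A1) on each $T$ to $\eta(v-c)-\eta_T\Pi_hv$, and (A2) to $\eta\pi-\eta_TJ_h\pi$, we get
$$h^{-1}\|e\|_2+\|\nabla e\|_2\lesssim\|\nabla(v-\Pi_hv)\|_2+r^{-1}\|v-c\|_{x,mr}+\tfrac hr\|\nabla v\|_{x,mr},\tag{3.3}$$
$$\|(I-J_h)(\eta\pi)\|_2\lesssim\|\pi-J_h\pi\|_2+\tfrac hr\|\pi\|_{x,mr}.\tag{3.4}$$
Here $m\ge3$ is a fixed constant. We take it so large that the functions on the left, and all patches $\omega_T$ used in deriving these bounds, are supported in or contained in $B(x,mr)$.

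**Lemma 5.** *With $\eta$, $r$, $c$ as above, $w=u-c$, and any constant $c'$,*
$$\Big|\int\eta|\nabla u|^2-(g,\eta w)\Big|\lesssim r^{-1}\|w\|_{x,mr}\big(\|\nabla u\|_{x,mr}+\|p-c'\|_{x,mr}+h\|g\|_{x,mr}\big).$$

*Proof.* Let $e=(I-\Pi_h)(\eta w)$. By (3.1) with $v=\eta w$, and since $u\in Z_h$, the expression inside the absolute value equals
$$(\nabla u,\nabla e-w\otimes\nabla\eta)-(g,e)+(p-c',w\cdot\nabla\eta)+\big((I-J_h)(\eta(p-c')),\operatorname{div}u\big).$$
Apply (3.3) and (3.4), where $\Pi_hu=u$ and $J_h(p-c')=p-c'$. On the elements involved, use the inverse inequality $h\|\nabla u\|_{L^2(T)}\lesssim\|w\|_{L^2(T)}$. ∎

**Lemma 6.** *For $h\le r_0\le1$ and a.e. $x$,*
$$|u(x)|\lesssim[u]_{x,r_0}+r_0[\nabla u]_{x,r_0}+r_0^2[g]_{x,r_0}.$$

*Proof.* We run a Campanato iteration down to the mesh scale. Fix $x$, extend $u$ by zero, and put
$$\Phi(r)=r[\nabla u]_{x,r}+r^2[g]_{x,r},\qquad 2\beta=1-d/q_0\in(0,\tfrac12].$$
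Let $c_\rho$ be the mean of $u$ on $B(x,\rho)$ if $\rho\le\delta(x)$, and let $c_\rho=0$ otherwise.

*Step 1.* We show that for $h\le\rho\le t\le1$,
$$[u-c_\rho]_{x,\rho}\lesssim\Big(\big(\tfrac\rho t\big)^{2\beta}+\tfrac t\rho\big(\tfrac h\rho\big)^\sigma\Big)\Phi(C_1t).\tag{3.5}$$
Assume the left side is nonzero. Let $a$ be the positive multiple of $1_{\Omega(x,\rho)}(u-c_\rho)$ with $\|a\|_2=\rho^{-d/2}$. Either $a$ has mean zero or $B(x,\rho)$ meets $\partial\Omega$. Hence Morrey's inequality gives $\|a\|_{W^{-1,q_0'}}\lesssim\rho^{2\beta}$. Sobolev's inequality gives $\|a\|_{H^{\sigma-1}}\lesssim\rho^{1-\sigma-d/2}$.

Let $(z,\pi)$ be as in (R3). The first bound in (R3), with the Sobolev and Hölder inequalities, gives
$$\|\nabla z\|_{q_0'}+\|\pi\|_{q_0'}\lesssim\rho^{2\beta},\qquad t^{-1}\|z\|_{x,mt}\lesssim t^{1-d/2}(\rho/t)^{2\beta}.$$
The second bound, with standard approximation and $\|\cdot\|_{x,mt}\lesssim t^\sigma\|\cdot\|_{H^\sigma}$, gives
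$$\varepsilon_h:=\|\nabla(z-\Pi_hz)\|_2+\|\pi-J_h\pi\|_2+\tfrac ht\big(\|\nabla z\|_{x,mt}+\|\pi\|_{x,mt}\big)\lesssim\rho^{1-d/2}(h/\rho)^\sigma .$$

Let $\eta$ be a cutoff for $B(x,t)$, $w=u-c_{2t}$ and $e=(I-\Pi_h)(\eta z)$. Then $\eta w\in H_0^1$ and $(\eta w,a)=[u-c_\rho]_{x,\rho}$. Test the equation for $z$ with $\eta w$, and use (3.1) with $v=\eta z$:
$$\begin{aligned}(\eta w,a)={}&(w\otimes\nabla\eta,\nabla z)-(w\cdot\nabla\eta,\pi)\\&+(\nabla u,\nabla e-z\otimes\nabla\eta)+(p-c',z\cdot\nabla\eta)+(g,\eta z-e)-(\operatorname{div}u,(I-J_h)(\eta\pi)).\end{aligned}$$
The Sobolev–Poincaré inequality gives $\|w\|_{L^{q_0}(\Omega(x,2t))}\lesssim t^{d/q_0}\Phi(4t)$. (If $2t>\delta(x)$, then $u$ vanishes on a fixed fraction of $B(x,4t)$.) So the first line is $\lesssim(\rho/t)^{2\beta}\Phi(4t)$. By (3.2)–(3.4), the second line is
$$\lesssim t^{d/2-1}\Phi(C_1t)\big(t^{-1}\|z\|_{x,mt}+\varepsilon_h\big)$$
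for some $C_1\ge4$. This proves (3.5).

*Step 2.* Lemma 5 with $c=c_{mr}$, together with (3.2), gives
$$(r[\nabla u]_{x,r})^2\lesssim[u-c_{mr}]_{x,mr}\,\Phi(C_2r)\qquad(r\ge h).$$
Also $r^2[g]_{x,r}\le(r/r_0)^{1/2}\Phi(r_0)$ for $r\le r_0$, since $d\le3$.

Let $\Lambda\ge m+C_2$ and $L\ge1$. For $r_1>0$ with $Lh\le r_1\le r_0$, put
$$M=\sup_{r_1\le r\le r_0}(r_0/r)^\beta\Phi(r)<\infty.$$
If $r_1\le r\le r_0/(C_1\Lambda)$, then (3.5) with $\rho=mr$ and $t=\Lambda r$ yields
$$(r_0/r)^\beta\Phi(r)\le C\big(\Lambda^{-\beta}+\Lambda^2L^{-\sigma}\big)^{1/2}M+\Phi(r_0).$$
Fix $\Lambda$, and then $L$, so that the coefficient of $M$ is at most $1/2$.

Note that $\Phi(r)\lesssim\Phi(r')$ whenever $r\le r'\lesssim r$. This covers the radii $r>r_0/(C_1\Lambda)$, so $M\lesssim\Phi(r_0)$. The same observation then covers $h\le r\le\min\{Lh,r_0\}$. Thus
$$\Phi(r)\lesssim(r/r_0)^\beta\Phi(r_0)\qquad(h\le r\le r_0).$$

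*Step 3.* By Poincaré's inequality, the means of $u$ on $B(x,r)$ and $B(x,r/2)$ differ by at most $C\Phi(r)$. Telescoping gives $[u]_{x,r}\lesssim[u]_{x,r_0}+\Phi(r_0)$ for $h\le r\le r_0$. If $h>0$, conclude with the inverse inequality $|u(x)|\lesssim[u]_{x,h}$. If $h=0$, let $r\to0$ at a Lebesgue point. ∎

Taking $r_0=1$ and $g=A_hu$ gives
$$\|u\|_\infty\lesssim\|A_hu\|_2\qquad(u\in D(A_h)).\tag{3.6}$$

## 4. The pressure is small on large scales

Fix $\ell>0$ with $h\le\ell\le1$, and put $G_0=|g|+\ell^{-1}|\nabla u|$. Take a maximal $\ell$-separated set $\{x_i\}\subset\Omega$. Let $\{\chi_i\}$ be a partition of unity on $\Omega$ subordinate to the balls $B(x_i,2\ell)$, with $|\nabla\chi_i|\lesssim\ell^{-1}$. Let $c_i$ be the mean of $p$ on $\Omega(x_i,2\ell)$, and set $\tilde p=\sum c_i\chi_i\in H^1$.

Since $p-\tilde p=\sum(p-c_i)\chi_i$ and $\nabla\tilde p=\sum(c_i-p)\nabla\chi_i$, estimate (3.2) gives
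$$|\nabla\tilde p|+\ell^{-1}|p-\tilde p|\prec_\ell G_0.\tag{4.1}$$
By (3.1), for $\xi\in L^2$ and $v\in H_0^1$,
$$(g-\nabla\tilde p,\xi)=(g-\nabla\tilde p,\xi-v)+(g,v-\Pi_hv)+(\nabla u,\nabla\Pi_hv)-(p-\tilde p,\operatorname{div}v).$$
By (A1), $|v-\Pi_hv|+\ell|\nabla\Pi_hv|\prec_\ell\ell|\nabla v|$. Hence (2.3) and the Cauchy–Schwarz inequality give, for every $\ell$-moderate weight $\varpi$,
$$|(g-\nabla\tilde p,\xi)|^2\lesssim\int G_0^2\varpi\;\int\big(|\xi-v|^2+\ell^2|\nabla v|^2\big)\varpi^{-1}.\tag{4.2}$$

We will take $\xi=\nabla\psi$, with $\psi$ as in the next lemma.

**Lemma 7.** *Let $\ell\le R\le1$. Let $a$ be a scalar function of mean zero, supported in $\Omega(x,R)$, with $\|a\|_2=R^{-1-d/2}$. Let $\psi\in H^1$ solve $(\nabla\psi,\nabla\zeta)=(a,\zeta)$ for all $\zeta\in H^1$, and put*
$$E=b_\ell|\nabla\psi|+\min\{\delta,\ell\}|\nabla^2\psi|.$$
*Then*
$$\int_\Omega E(y)^2K_R(x,y)^{-1}dy\lesssim(\ell/R)^{2s}.$$

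*Proof.* Put $\delta_r=\min\{\delta,r\}$ and $\Psi_r=\delta_r^{-s}|\nabla\psi|+\delta_r^{1-s}|\nabla^2\psi|$.

*Step 1: local regularity.* We claim that for $y\in\Omega$ and $r\lesssim1$,
$$\|\Psi_r\|_{y,r}\lesssim r^{-s}X,\qquad X:=\|\nabla\psi\|_{y,4\kappa r}+r\|a\|_{y,4\kappa r}.\tag{4.3}$$
Let $\eta$ be a cutoff for $B(y,2r)$, and normalize $\psi$ to have mean zero on $U=U(y,4r)$. For $\zeta\in H^1$,
$$(\nabla(\eta\psi),\nabla\zeta)=(\psi\nabla\eta,\nabla\zeta)+(a_1,\zeta),\qquad a_1=\eta a-\nabla\eta\cdot\nabla\psi .$$
Taking $\zeta=1$ shows that $a_1$ has mean zero. By (G), $a_1=-\operatorname{div}\xi_1$ with $\xi_1\in H_0^1(U)$. Thus $\nabla(\eta\psi)=(I-P)\xi$, where $\xi=\psi\nabla\eta+\xi_1$ satisfies $\|\xi\|_2+r\|\nabla\xi\|_2\lesssim X$. By (R2) and interpolation,
$$\|\delta^{-s}\nabla(\eta\psi)\|_2\lesssim\|\xi\|_{H^s}\lesssim r^{-s}X.$$
Hence $\|\delta_r^{-s}\nabla\psi\|_{y,2r}\lesssim r^{-s}X$.

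For the second derivatives, cover $\Omega(y,r)$ by balls $B(z,t)$, with $z\in\Omega(y,r)$ and $t=\delta_r(z)/4$, whose doubles have bounded overlap. Multiply the interior estimate
$$t\|\nabla^2\psi\|_{z,t}\lesssim\|\nabla\psi\|_{z,2t}+t\|a\|_{z,2t}$$
by $t^{-s}$, square and sum. This proves (4.3).

*Step 2: decay.* Let $D_0=\Omega(x,R)$ and $D_j=\Omega(x,2^jR)\setminus\Omega(x,2^{j-1}R)$ for $j\ge1$. Fix $j$ with $D_j\neq\emptyset$, and put $\rho=2^jR$ and $n_j=1+2^jb_R$. We claim that
$$\int_{D_j}\Psi_\rho^2\lesssim\rho^{-d-2s}n_j(x)^{2-4\gamma}.\tag{4.4}$$
Poincaré's inequality gives $|(a,w)|\lesssim[\nabla w]_{x,\kappa R}$ for all $w\in H^1$. In particular $\|\nabla\psi\|_2\lesssim R^{-d/2}$. With (4.3), this proves (4.4) when $2^j\le4\kappa$.

Suppose $2^j>4\kappa$. Let $\xi$ vanish on $B(x,\rho/4)$ with $\|\xi\|_2=1$, and write $(I-P)\xi=\nabla w$. Then (2.1) applies to $w$ on $B(x,\rho/4)$, so
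$$|(\nabla\psi,\xi)|=|(a,w)|\lesssim[\nabla w]_{x,\kappa R}\lesssim\rho^{-d/2}n_j(x)^{1-2\gamma}.$$
By duality, the right side bounds $\|\nabla\psi\|_{L^2(\Omega\setminus B(x,\rho/4))}$. Cover $D_j$ by boundedly many balls of radius $\rho/(16\kappa)$ centred in $D_j$. Their $4\kappa$-fold dilates miss $B(x,\rho/4)$, which contains the support of $a$. Now (4.3) gives (4.4).

*Step 3: summation.* Since $\ell\le R\le\rho$,
$$E\lesssim\frac{\ell}{\ell+\delta_\rho}\,\delta_\rho^s\,\Psi_\rho\le\ell^s\Big(\frac R{R+\delta_\rho}\Big)^{1-s}\Psi_\rho\le\ell^s(2^{-j}n_j)^{1/2+\gamma}\Psi_\rho .\tag{4.5}$$
For $y\in D_j$ we also have
$$K_R(x,y)\gtrsim\rho^{-d}\Big(2^{-3j/2}+2^{j(1-\gamma)}\big(b_R(x)b_R(y)\big)^{1+\gamma}\Big)\gtrsim\rho^{-d}\,2^{-j(2-\gamma)}\,n_j(x)^{2-4\gamma}n_j(y)^{1+2\gamma}.\tag{4.6}$$
To check the last inequality, distinguish two cases.

- If $\delta(x)\ge2\rho$, then $n_j(x),n_j(y)\le2$. The first summand suffices, as $2-\gamma\ge3/2$.
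- If $\delta(x)<2\rho$, then $n_j\simeq2^jb_R$ at both points. The second summand suffices, as $b_R\le1$ and both $2-4\gamma$ and $1+2\gamma$ are at least $1+\gamma$.

Combining (4.4)–(4.6) and using $2s=1-2\gamma$, we get
$$\int_{D_j}E^2K_R(x,\cdot)^{-1}\lesssim\ell^{2s}\,2^{-j(1+2\gamma)}\,2^{j(2-\gamma)}\rho^{-2s}=(\ell/R)^{2s}\,2^{-j\gamma}.$$
Sum over $j$. ∎

**Proposition 8.** *Suppose $g=g_0+\nabla\phi$ with $g_0\in Y_h$ and $\phi\in H^1$. Put $G=|g_0|+|\nabla\phi|+\ell^{-1}|\nabla u|$. For $\ell\le R\le1$,*
$$\inf_cR^{-1}[p-c]_{x,R}\lesssim(\ell/R)^s\,(K_RG^2)(x)^{1/2}+[\nabla\phi]_{x,\kappa R}.$$

*Proof.* Let $a$, $\psi$, $E$ be as in Lemma 7. Since $g_0$ is orthogonal to $\nabla I_h\psi$,
$$(\phi-\tilde p,a)=(\nabla\phi-\nabla\tilde p,\nabla\psi)=(g-\nabla\tilde p,\nabla\psi)-(g_0,\nabla(\psi-I_h\psi)).$$

Let $\chi$ be Lipschitz, with $0\le\chi\le 1$, $\chi=0$ on $\{\delta\le\ell\}$, $\chi=1$ on $\{\delta\ge2\ell\}$ and $|\nabla\chi|\le\ell^{-1}$. Then $v=\chi\nabla\psi\in H_0^1$, and
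$$|\nabla\psi-v|+\ell|\nabla v|\lesssim E.$$

Moreover $|\nabla(\psi-I_h\psi)|\prec_\ell E$. Indeed, on element patches that meet $\{\delta<\ell\}$ we have $b_\ell\simeq1$, and we use the $H^1$-stability of $I_h$. On the other patches we use the interpolation error bound $Ch\|\nabla^2\psi\|$.

Apply (4.2) and (2.3) with $\varpi=K_R(x,\cdot)$, and then Lemma 7:
$$|(\phi-\tilde p,a)|\lesssim(\ell/R)^s(K_RG^2)(x)^{1/2}.$$
The supremum of the left side over all admissible $a$ is $\inf_cR^{-1}[\phi-\tilde p-c]_{x,R}$. Finally, (4.1) gives $R^{-1}[p-\tilde p]_{x,R}\lesssim(\ell/R)(K_RG^2)(x)^{1/2}$, and Poincaré's inequality bounds the oscillation of $\phi$. ∎

## 5. Proof of Theorem 2

Let $u=(\lambda+A_h)^{-1}P_hf$. Sections 3 and 4 apply with $g=f-\lambda u$ and $g_0=f_0-\lambda u\in Y_h$. Put
$$W=|\lambda u|+\ell^{-1}|\nabla u|,\qquad F=|f_0|+|\nabla\phi|.$$
We first prove that
$$K_\ell W^2\lesssim K_\ell F^2 .\tag{5.1}$$
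Let $\lambda\in\Sigma_\theta$ and $R=N\ell$, where $N\ge1$ will be fixed. We use the elementary bound $|\lambda a+b|\gtrsim|\lambda|a+b$ for $a,b\ge0$.

*The case $mR\le1$.* Here $\ell<1$, so $\ell^{-2}\le|\lambda|$. Until $N$ is fixed, all constants are independent of $N$. Apply Lemma 5 with $r=R$ and $c=0$, and multiply by $|\lambda|R^{-d}$. Since $h/R\le\ell/R=1/N$,
$$[W]_{x,R}^2\lesssim[W]_{x,mR}\Big([F]_{x,mR}+N^{-1}[W]_{x,mR}+\inf_cR^{-1}[p-c]_{x,mR}\Big).\tag{5.2}$$
Proposition 8 at radius $mR$ and Young's inequality give
$$[W]^2_{x,R}\lesssim N^{-s}(K_RW^2)(x)+N^s(K_RF^2)(x)\qquad(x\in\Omega).$$
Apply $K_R$ to this inequality. By Fubini's theorem and the moderateness of the kernel, $K_RW^2\lesssim K_R([W]^2_{\cdot,R})$. Lemma 4 therefore yields
$$K_RW^2\le CN^{-s}K_RW^2+CN^sK_RF^2 .$$
The function $K_RW^2$ is finite, because $W\in L^2$. Fix $N$ with $CN^{-s}\le1/2$ and absorb the first term. As $K_R\simeq K_\ell$ for this fixed $N$, we obtain (5.1).

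*The case $mR>1$.* Now $\ell\simeq1$, so $K_\ell(x,y)\simeq1$. Then (5.1) follows from Poincaré's inequality and the energy estimate
$$|\lambda|\|u\|_2^2+\|\nabla u\|_2^2\lesssim\|f\|_2\|u\|_2.$$

*Arbitrary $\lambda$ with $|\lambda|\ge Nh^{-2}$.* Here $\ell=h$. The sector condition was used only for (5.2) and for the energy estimate. By the inverse inequality, $\|A_h\|_{L^2\to L^2}\le|\lambda|/2$ if $N$ is large, so $u$ exists and the energy estimate holds. For (5.2), use $|\lambda|a+b\le|\lambda a+b|+2b$ instead. The additional term satisfies
$$|\lambda|R^{-d}\int\eta|\nabla u|^2\lesssim|\lambda|h^{-2}[u]_{x,mR}^2\le N^{-1}[W]^2_{x,mR}.$$
So (5.2) holds again, and (5.1) follows for a sufficiently large fixed $N$.

*Conclusion.* If $\ell=h$, the inverse inequality gives $|\lambda u(x)|\lesssim[W]_{x,\ell}$. Otherwise $|\lambda|\ell^2\le1$, and Lemma 6 with $r_0=\ell$ gives $|\lambda u(x)|\lesssim[W]_{x,\ell}+[F]_{x,\ell}$. In both cases (5.1) yields $|\lambda u|^2\lesssim K_\ell F^2$. ∎

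## 6. Proofs of Theorem 1 and Corollary 3

### Part (a)

Let $2\le q\le\infty$ and $f\in Y_h^q$. In Theorem 2 choose $f_0=Pf$ if $q<q_\Omega$, and $f_0=f$ otherwise. Then $F=|f_0|+|\nabla\phi|$ satisfies $\|F\|_q\lesssim\|f\|_q$.

Since $K_\ell$ is symmetric and $K_\ell1\lesssim1$, it is uniformly bounded on $L^{q/2}$. This proves the bound for $\mathcal R(\lambda)$. For $q_\Omega'<q<2$, use duality and $\mathcal R(\lambda)^*=\mathcal R(\bar\lambda)$.

As $\lambda\to+\infty$, $\mathcal R(\lambda)f\to P_hf$ in $L^2$, which gives the bound for $P_h$. The semigroup bounds follow from the usual contour integral, with a sector angle larger than $\pi/2$.

### Part (b)

We first prove the $R$-bound
$$\Big\|\Big(\sum_j|\mathcal R(\lambda_j)f_j|^2\Big)^{1/2}\Big\|_q\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_q\qquad(\lambda_j\in\Sigma_\theta,\ f_j\in Y_h^q).\tag{6.1}$$
Let $2<q<\infty$, and let $w\ge0$ have norm one in $L^{(q/2)'}$. Define $F_j$ as in (a). By Theorem 2, symmetry and Lemma 4,
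$$\int\sum_j|\mathcal R(\lambda_j)f_j|^2w\lesssim\int\sum_jF_j^2\;\sup_{\ell\le1}K_\ell w\lesssim\Big\|\sum_jF_j^2\Big\|_{q/2}.$$
This gives (6.1), since for $q<q_\Omega$ the operator $P$ is also bounded on $\ell^2$-valued $L^q$. The case $q=2$ follows from (a), and the case $q<2$ by duality.

Let $\mathcal Y$ be the closure of $Y_h^q$ in $L^q$. Its UMD constant is at most that of $L^q$. The map $f\mapsto u'$ is the Fourier multiplier with symbol $M(\tau)=\mathcal R(i\tau)\in\mathcal L(\mathcal Y)$, and $\tau M'(\tau)=M(\tau)-M(\tau)^2$. Both families are $R$-bounded by (6.1).

Weis's theorem [26] states that such a multiplier is bounded on $L^r(\mathbb R;\mathcal Y)$, with a bound depending only on $r$, the UMD constant and the $R$-bounds. Finally, $A_hu=P_hf-u'$.

### Part (c)

The case $q=2$ is the spectral theorem, and $q<2$ follows by duality. Let $2<q<\infty$ and $\|\varphi\|_\infty\le1$. We interpolate between an $R$-bound and almost orthogonality in $L^2$, in the spirit of [7, 19].

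*Step 1: a negative norm bound.* For $u\in D(A_h)$ and $0<\ell\le1$,
$$\|A_hu\|_{H^{-s}}\lesssim\ell^s\big(\|A_hu\|_2+\ell^{-1}\|\nabla u\|_2\big).\tag{6.2}$$
Suppose first that $\ell\ge h$. Let $g=A_hu\in Y_h$, and let $\tilde p$ be as in Section 4. Split $\xi\in H^s$ as $P\xi+\nabla\psi$. Then
$$(g,\xi)=(g-\nabla\tilde p,P\xi)+(g,\nabla(\psi-I_h\psi)).$$
By (R2), $\|\nabla(\psi-I_h\psi)\|_2\lesssim h^s\|\xi\|_{H^s}$, and some $v\in H_0^1$ satisfies
$$\|P\xi-v\|_2+\ell\|\nabla v\|_2\lesssim\ell^s\|\xi\|_{H^s}.$$
Now (4.2) with $\varpi=1$ gives (6.2).

If $\ell<h$, use the case $\ell=h$ and the inverse inequality $\|A_hu\|_2\lesssim h^{-1}\|\nabla u\|_2$. They bound the left side of (6.2) by $Ch^{s-1}\|\nabla u\|_2\le C\ell^{s-1}\|\nabla u\|_2$.

*Step 2: a projection onto $Y_h$.* By (R4), $\mathcal N_h=\nabla I_h\mathcal G$ is a projection onto $\nabla S_h$, uniformly bounded on $L^t$ for each $1<t<\infty$.

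It is uniformly bounded on $H^{-s}$, because $I_h$ is stable in $H^{1-s}$. It is also uniformly bounded on $H^s$. Indeed, $I_h$ is stable in $H^s$, and for $h>0$ the piecewise polynomial $\nabla I_h\psi-I_h\nabla\psi$ has $L^2$ norm $\lesssim h^s\|\psi\|_{H^{1+s}}$. The inverse inequality $\|\cdot\|_{H^s}\lesssim h^{-s}\|\cdot\|_2$ applies to it, since $s<1/2$.

Thus $I-\mathcal N_h^*$ is a projection onto $Y_h$, uniformly bounded on each $L^t$ and on $H^{\pm s}$.

If $q\ge q_\Omega$, put $\mathcal B=I-\mathcal N_h^*$ and $q_1=2q$. Otherwise put $\mathcal B=I$ and choose $q_1\in(q,q_\Omega)$. In both cases $\mathcal B$ maps $L^{q_1}$ into $Y_h^{q_1}$ and is the identity on $Y_h^q$.

*Step 3: dyadic pieces.* Let $\mu(z)=(1+z)^{-1}-(1+4z)^{-1}$, so that
$$1=(1+z)^{-1}+\sum_{k\ge1}\mu(4^{-k}z).$$
By (3.6), $\varphi(A_h)(1+A_h)^{-1}P_h$ is uniformly bounded from $L^2$ to $L^\infty$. It remains to bound the partial sums of $\sum_kL_k\mathcal B$ on $L^q$, where
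$$L_k=\varphi(A_h)\mu(4^{-k}A_h)P_h=\frac1{2\pi i}\int_{\partial\Sigma_{\theta/2}}\varphi(4^kz)\,\mu(z)\,\mathcal R(-4^kz)\,\frac{dz}z .$$
Estimate (6.1) holds for every sector angle less than $\pi$. By Minkowski's inequality, the family $\{L_k\mathcal B\}$ is therefore $R$-bounded on $L^{q_1}$.

The spectral theorem gives
$$\|L_kf\|_2+2^{-k}\|\nabla L_kf\|_2+2^k\|\nabla A_h^{-1}L_kf\|_2\lesssim\|f\|_2.$$
Interpolation, and (6.2) with $\ell=2^{-k}$, yield $\|L_k\|_{L^2\to H^{t}}\lesssim2^{kt}$ for $t=\pm s$. The adjoint $L_k^*$ has the same form as $L_k$. With Step 2 we obtain
$$\|L_k\mathcal B\|_{L^2\to H^t}+\|L_k\mathcal B\|_{H^{-t}\to L^2}\lesssim2^{kt}\qquad(t=\pm s).\tag{6.3}$$

*Step 4: summation.* Regard $L_k\mathcal B$ as an operator on $\mathbb R^d$, by restriction and extension by zero. Take an inhomogeneous Littlewood–Paley decomposition $I=\sum_{j\ge0}\Delta_j^2$, with $\Delta_j=0$ for $j<0$. For $i,j\in\mathbb Z$ and $n\ge1$, put
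$$\mathcal S_{ij}=\sum_{k=1}^n\Delta_{k+i}^2\,L_k\mathcal B\,\Delta_{k+j}^2 .$$
By (6.3) and (R2),
$$\|\Delta_{k+i}L_k\mathcal B\Delta_{k+j}\|_{L^2\to L^2}\lesssim2^{-s\max\{|i|,|j|\}}.$$
By almost orthogonality, $\mathcal S_{ij}$ obeys the same $L^2$ bound. The Littlewood–Paley inequalities and the $R$-bound give $\|\mathcal S_{ij}\|_{L^{q_1}\to L^{q_1}}\lesssim1$.

By interpolation, the $L^q$ operator norms of the $\mathcal S_{ij}$ are summable over $(i,j)$, uniformly in $n$ and $h$. The sum of the $\mathcal S_{ij}$ is $\sum_{k\le n}L_k\mathcal B$. Let $n\to\infty$, using strong convergence in $L^2$ and Fatou's lemma. This proves (c). ∎

### Proof of Corollary 3

Put $w=u-u_h^S$, which takes values in $Y_h$, and $e=P_hu-u_h$. Since $(P_hu)'+A_hu_h^S=P_hf$, we have $e'+A_he=A_hP_hw$ and $e(0)=0$. Hence
$$u(t)-u_h(t)=(I-P_h)w(t)+\int_0^tA_he^{-(t-\tau)A_h}P_hw(\tau)\,d\tau .$$
The first estimate follows from Theorem 1(a) and (b).

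For the second, equip $Z_h$ with the maximum norm. Theorem 2 on the circle $|\lambda|=Nh^{-2}$ and Cauchy's formula give $\|A_h\|\lesssim h^{-2}$. Together with Theorem 1(a) and (3.6), this yields
$$\|A_he^{-tA_h}\|\lesssim\min\{h^{-2},\,t^{-1},\,t^{-2}\}.$$
The integral of the right side over $(0,\infty)$ is $\lesssim\log(2+1/h)$. Finally, $\|P_hw\|_\infty\lesssim\|w\|_\infty$ by Theorem 1(a). ∎
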